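\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\pe}{\preccurlyeq}
\newcommand{\av}{\operatorname*{avg}}
\newcommand{\tpsi}{\widetilde\psi}
\def\<{\langle}
\def\>{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\title{The Low Density Limit of a Random Schr\"odinger Equation\\
with Strong and Slowly Decaying Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

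\begin{abstract}
We consider a quantum particle in $\R^3$ among Poisson distributed obstacles
of low density. The obstacle potential is smooth and radial, has arbitrary size
and sign, and may have an untruncated tail $|x|^{-\beta}$ with any $\beta>1$.
We prove that the Husimi function converges in probability to the solution of
the linear Boltzmann equation with the full quantum cross section. For tails
with $\beta\le2$ this is an equation without angular cutoff. At $\beta=1$ its
collision operator diverges, so the range of exponents is optimal.
\end{abstract}

\section{The Model and the Result}

A quantum particle that moves through a dilute gas of fixed obstacles should
obey a linear Boltzmann equation whose kernel is the cross section of a single
obstacle. Eng and Erd\H os \cite{EE} proved this, on average over the
obstacles, for a potential that is small and decays very fast. The Boltzmann
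equation itself needs neither restriction. It is meaningful for a potential of
any size that decays faster than the Coulomb potential, and we derive it in this
range of decay rates. For slow decay the particle undergoes infinitely many
collisions per unit of macroscopic time, so we cannot expand in the number of
collisions.

Let $V$ be a real, smooth, radial function on $\R^3$ such that, for some
$\beta>1$ and every multi-index $\alpha$,
\begin{equation}\label{V}
 |\partial^\alpha V(x)|\le C_\alpha\<x\>^{-\beta-|\alpha|},\qquad
 \<x\>:=(1+x^2)^{1/2}.
\end{equation}
Let $\omega$ be a Poisson process in $\R^3$ of density $\varrho=\varrho_0\ep$,
with $\varrho_0>0$ fixed. We study
\begin{equation}\label{Sch}
 i\partial_t\psi_t=\Big(-\frac12\Delta+W_\omega\Big)\psi_t,\qquad
 W_\omega(x):=\lim_{n\to\infty}\sum_{y\in\omega,\,|y|\le n}\big[V(x-y)-V(y)\big].
\end{equation}
The subtracted constant only changes the phase of $\psi_t$. The limit exists
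because the summand is square integrable in $y$ and the mean of the sum is
$O(n^{1-\beta})$ by radial symmetry. The field $\nabla W_\omega$ is stationary,
isotropic and has all moments. Hence $W_\omega=O(\<x\>^2)$ almost surely, and
the Hamiltonian is essentially self-adjoint \cite[Theorem X.38]{RS}.

The macroscopic variables are $(X,T)=(\ep x,\ep t)$, and the momentum $P$ is
not rescaled. The Wigner transform of $\psi$ is
$(2\pi)^{-3}\int\overline{\psi(x+y/2)}\psi(x-y/2)e^{iP\cdot y}dy$.
Fix $0<\mu\le1/2$. We rescale the Wigner transform of $\psi_{T/\ep}$ to the
variables $(X,P)$ and convolve it with a Gaussian of variance $\ep^{2\mu}/2$ in
each coordinate. This gives the Husimi function $\cH^\ep_T$, a random
probability measure on $\R^6$.

Let $S(E)$ be the scattering matrix of $-\frac12\Delta+V$ at energy $E=P^2/2$.
We write its kernel away from the diagonal as $\frac{i|P|}{2\pi}f(P',P)$, so
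that $f$ is the scattering amplitude. The linear Boltzmann equation is
\begin{equation}\label{Bol}
 \partial_TF_T+P\cdot\nabla_XF_T=\cL F_T,\qquad
 \cL a(P):=\varrho_0|P|\int_{S^2}|f(|P|n,P)|^2\big[a(|P|n)-a(P)\big]dn ,
\end{equation}
where one first integrates over the circles $n\cdot P=\mathrm{const}$. We will
show that $\int|f(P',P)|^2|P'-P|^2dn<\infty$, and that (\ref{Bol}) has a unique
weak solution among continuous curves of probability measures on
$\R^3\times(\R^3\setminus\{0\})$.

\begin{main}
Let $V$ be radial and satisfy (\ref{V}) with $\beta>1$. Let $\psi_0^\ep$ be
deterministic unit vectors whose Husimi functions converge weakly to a
probability measure $F_0$ with $F_0(\{P=0\})=0$. Assume one of the following:
\begin{itemize}
\item[(A)] $\beta\ge2$;
\item[(B)] $V(x)=c_0|x|^{-\beta}+O(|x|^{-\beta'})$ as $|x|\to\infty$, with
$c_0\ne0$ and $\beta'>\beta$;
\item[(C)] the spherical means of $|\widehat{\psi_0^\ep}|^2$ are bounded
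uniformly in $\ep$.
\end{itemize}
Then for every $T\ge0$ and every bounded continuous function $J$,
\[
 \lim_{\ep\to0}\bE\,\Big|\int J\,d\cH^\ep_T-\int J\,dF_T\Big|=0,
\]
where $F_T$ solves (\ref{Bol}) with initial data $F_0$.
\end{main}

No smallness is assumed, and $V$ may have bound states. By (A) and (B), the
theorem holds with no further condition on the initial data for all rapidly
decaying potentials and for all power tails with $\beta>1$. This includes the
data $\ep^{3/2}h(\ep x)e^{iu_0\cdot x}$, $u_0\ne0$, of \cite{EE}. By (C), it
holds for every potential in the class (\ref{V}) if the initial energy is spread
out. For $\beta=1$ the Rutherford formula $|f|^2\sim|P'-P|^{-4}$ makes the
integral in (\ref{Bol}) diverge. The limit is deterministic, so the Husimi
functions at finitely many times converge jointly. This question was raised at
the end of the introduction of \cite{EE}.

Two cases are not covered. One is mass at $P=0$, which \cite{EE} allows for its
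small potentials. The other is an irregular tail with $\beta<2$ combined with
data that violate (C).

The theorem of \cite{EE} concerns $\bE\,\cH^\ep_T$ and assumes that
$\|\<x\>^{50}\<\nabla\>^{50}V\|_2$ is small. It uses uniformly distributed
obstacles in a box whose size is sent to infinity first. Mikkelsen \cite{Mi}
treated the Poisson process in $\R^3$ and general initial Wigner measures, again
in expectation and for small Schwartz potentials. Griffin \cite{Gr} allowed
general configurations at the price of a damping term. The weak coupling limit
is due to Spohn \cite{Sp} and to Erd\H os and Yau \cite{EY}, and its
self-averaging to Chen \cite{Ch} and Butz \cite{Bu}. For the classical Lorentz
gas, Desvillettes and Pulvirenti \cite{DP} obtained the equation without cutoff
from truncated power laws. Nota, Simonella and Vel\'azquez \cite{NSV} analyzed
untruncated fields and the borderline between the Boltzmann and Landau regimes.

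Our proof uses resolvents rather than Feynman diagrams. In this it follows
Black, Drogin and Hern\'andez \cite{BDH1,BDH2}, from whom we take the idea of
comparing the operators $|H-z|^{-1/2}$ of two Hamiltonians by matrix
concentration. With long tails the free Hamiltonian is not a valid reference.
We use instead the Hamiltonian obtained by averaging over small displacements of
the obstacles. In Sections \ref{S:prop} and \ref{S:tech} we control it by a
perturbed test function argument, in the tradition of \cite{KP}, and restore the
cores of the obstacles by a multiple scattering parametrix \cite{Lax}. In
Section \ref{S:err} we show that the particle does not return to an obstacle
that it has left. There we use a collapsing estimate of the type of \cite{KM}, a
dilation identity as in \cite{Mo}, and exchangeable pairs as in \cite{Cha}.
Section \ref{S:wig} derives (\ref{Bol}).

\section{Preliminaries}

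\subsection{Notation}

We may assume $\beta\le2$, and we use (B) only for $\beta<2$. Put
$\sigma:=\min(\beta-1,1/4)$. We write $p=-i\nabla$, $H_0=p^2/2$,
$\tau_v=e^{iv\cdot p}$ and $V_y=V(\cdot-y)$. The symbol $B_r$ denotes any ball
of radius $r\ge1$, and $(u,v)=\int uv$ is the bilinear pairing. We fix a smooth
radial $0\le\zeta\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. We
also fix a smooth radial probability density $\varpi$ supported in $B(0,1)$, and
set $\varpi_b=b^{-3}\varpi(\cdot/b)$. We will often use
\[
 w_y:=\<x-y\>^{-1/2-\sigma/4},\qquad |V_y|\lesssim\<x-y\>^{-\sigma/2}w_y^2 .
\]

Exponents $c,C>0$ depend only on $V$. Constants implicit in $\lesssim$ may depend
on all fixed data. For two fixed powers $R,R'$ of $1/\ep$, we write $R\ll R'$ if
the exponent of $R$ is a sufficiently small multiple of that of $R'$. Two such
powers are used throughout:
\[
 \Lambda\ll b_1\ll\ep^{-1},\qquad\text{and we put}\quad \ell_*:=\Lambda/\ep .
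\]
The exponent of $\Lambda$ is chosen last, and $c,C$ do not depend on it.

A quantity is \emph{negligible} if it is $O(\ep^N)$ for every $N$. We write
$A\prec B$ if, for every $\nu>0$, we have $A\le\ep^{-\nu}B$ outside an event of
negligible probability. We write $A\pe B$ if $A\prec\Lambda^CB$. All our
quantities have crude bounds, and Lipschitz constants in their parameters, that
are polynomial in $1/\ep$ and in the number of obstacles. Such estimates are
therefore uniform in the parameters, by a union bound over a net, and the
exceptional events do not affect expectations.

Fix a compact interval $I\subset(0,\infty)$ and a radial
$\chi_0\in C_c^\infty(\R^3\setminus\{0\})$ equal to $1$ near $\{p^2/2\in I\}$.
Spectral parameters are $z=E+i\eta$ with $E\in I$ and $\ep\le\eta\le1$. Our
estimates remain true if $z$ is moved by $\eta/2$. For a Hamiltonian $H$ we put
\[
 G=(H-z)^{-1},\qquad Y=|G|^{1/2},\qquad G=Y\Theta Y\ \text{ with $\Theta$ unitary},
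\]
and we use matching subscripts for $H_0$ and other Hamiltonians.

Until Section \ref{S:end} we assume that
\begin{equation}\label{data}
 \|\psi_0\|\le1,\qquad\|x\psi_0\|\lesssim\ep^{-1},\qquad
 \operatorname{supp}\widehat\psi_0\subset\{p^2/2\in I_0\},
\end{equation}
where $I_0$ is a compact subset of the interior of $I$. The data of the Main
Theorem can be brought to this form, with an arbitrarily small error in $L^2$, by
radial cutoffs in $\ep x$ and then in $p$. These cutoffs preserve (C).

\subsection{Finite Volume and Fields}

Let $\rho:=\varrho\,\zeta(\cdot/4\ell_*)*\varpi_\Lambda*\varpi_{b_1}$, so that
$\rho=\varrho$ on $B(0,3\ell_*)$. Split the obstacles into independent Poisson
processes of intensities $\rho$ and $\varrho-\rho$. From now on
$\omega=\{y_j\}$ denotes the first one. Let $W_{\rm out}$ be $\zeta(x/\ell_*)$
times the centered sum of $V(x-y)-V(y)$ over the second one. Set
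\[
 H=H_0+W,\qquad W(x):=\int V(x-y)(\omega-\rho)(dy)+W_{\rm out}(x).
\]
Bernstein's inequality gives $\|W\|_\infty\prec1$ and
$|\partial^\alpha W_{\rm out}|\prec\ell_*^{-\beta-|\alpha|}(\ep\ell_*^3)^{1/2}$.

On $B(0,\ell_*)$, $W$ and $W_\omega$ differ by a constant. For
$\psi_t=e^{-itH}\psi_0$ and $t\lesssim1/\ep$ we have $\|p\psi_t\|\prec1$ and
$\|x\psi_t\|\prec1/\ep$. Duhamel's formula for $\zeta(2x/\ell_*)\psi_t$ then
shows that $\psi_t$ agrees with the solution of (\ref{Sch}) up to a phase and an
error $\prec\Lambda^{-1}$. The same holds if $\psi_0$ is translated by at most
$\ell_*/10$. We may therefore work with $H$.

A \emph{field of scale} $\ell$ is a function
\[
 f_\ell(x)=\int f\Big(\frac{x-y}\ell\Big)(\omega-\rho)(dy),\qquad
 \operatorname{supp}\widehat f\subset\{1/2\le|k|\le2\},
\]
whose profile $f$ ranges over a bounded set of Schwartz functions. We count
$\ell_*^{\beta+|\alpha|}\partial^\alpha W_{\rm out}$ and its translates as fields
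of scale $\ell_*$. Then
\begin{equation}\label{sup}
 \|f_\ell\|_\infty\prec1+\big(\ep\min(\ell,\ell_*)^3\big)^{1/2}.
\end{equation}
For $\ell\le1/\ep$ the term with $\rho$ is negligible, because $f$ has vanishing
moments. Sums over scales are dyadic. The Littlewood--Paley decomposition of $V$
gives, for $R\ll1/\ep$ and up to negligible errors,
\begin{equation}\label{LP}
 W=\sum_jV^{\le R}_{y_j}+W^{>R},\qquad
 W^{>R}=\sum_{\ell>R}\ell^{-\beta}f_\ell,\qquad\|W^{>R}\|_\infty\prec R^{-1}.
\end{equation}
Here $V^{\le R}$ is radial and decays rapidly beyond distance $R$. In particular
$|W(x)|\prec1/R$ if there is no obstacle within distance $R^2$ of $x$.
Similarly, if $g$ is a Schwartz function with compactly supported Fourier
transform and $\ell\le t\le1/\ep$, then
\begin{equation}\label{low}
 \sum_jg\Big(\frac{x-y_j}\ell\Big)=\sum_{\ell\lesssim\ell'\le t}
 (\ell/\ell')^3f_{\ell'}(x)+O_\prec\big(\ep\ell^3+(\ell/t)^3\big).
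\end{equation}
We put $n_\ell(x):=\sum_j\<(x-y_j)/\ell\>^{-3-\sigma}$.

A superscript $y$ means that an obstacle has been added at $y$. Mecke's formula
\cite[Theorem 4.1]{LP} reads
\begin{equation}\label{Mecke}
 \bE\sum_j\Phi(y_j,\omega)=\int\rho(y)\,\bE\,\Phi(y,\omega^y)\,dy .
\end{equation}
It shows that our estimates for $H$ also hold for $H^y=H+V_y$, outside a set of
pairs $(y,\omega)$ of negligible measure. We ignore that set.

\subsection{Properties of the Resolvent}

Since $\|\<p\>G\|\prec1/\eta$, conjugation with exponential weights shows that
\begin{equation}\label{CT}
 G\ \text{ is negligible between sets at distance }\ge\Lambda^{1/2}/\eta .
\end{equation}
Local elliptic regularity gives
\begin{equation}\label{ell}
 |u(x)|\prec\|1_{B(x,1)}u\|+\|1_{B(x,1)}(H-z)u\| .
\end{equation}
We use three classical facts, valid for $E\in I$ and $0\le\eta\le1$.
First, $\|1_{B_r}G_01_{B_{r'}}\|\lesssim\sqrt{rr'}$ \cite{AH}.
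Second, $w_0G_0w_0$ is compact and norm continuous in $z$.
Third, $1+w_0G_0w_0v$ is invertible whenever $w_0^2v$ is a real bounded potential
that is $O(\<x\>^{-1-\sigma})$ \cite{Ag,Ka}.
The first fact and the explicit kernel of $G_0$ imply
$\|w_yG_0w_{y'}\|\lesssim\<y-y'\>^{-c}$.

\begin{lemma}\label{L:few}
Fix $N$. With $w=\sum_{j\le N}w_{y_j}$, the operator
$w(H_0+\sum_{j\le N}V_{y_j}-z)^{-1}w$ is bounded uniformly in $y_1,\dots,y_N$,
$E\in I$ and $0<\eta\le1$.
\end{lemma}
\begin{proof}
For configurations of bounded diameter this follows from the facts above and
compactness. A configuration of large diameter splits into two distant groups
$A,A'$, for which we know the claim by induction. In the obvious notation
$G=G^A-G^AV_{A'}G$, and $w_AG^Aw_{A'}=(w_A-w_AG^AV_A)G_0w_{A'}$ is small. Hence
$\|w_AGw\|\le C+\frac12\|w_{A'}Gw\|$, and the same holds with $A$ and $A'$
exchanged.
\end{proof}

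\begin{lemma}\label{L:comp}
Let $H'$ and $H''$ differ from $H_0$ by symmetric operators bounded by
$O_\prec(\<p\>)$. Fix $E$, and suppose that $\|Y'^{-1}G''Y'^{-1}\|\prec1$ for all
$\eta\in[\eta_0,1]$. Then
\[
 Y''^2\prec(\eta_0/\eta)\,Y'^2\qquad\text{for }\eta\le\eta_0 .
\]
The hypothesis holds if $\|Y'(H''-H')Y'\|\le1/2$ at $\eta=\eta_0$.
\end{lemma}
\begin{proof}
By the spectral theorem, with a dyadic sum,
\[
 |H''-E-i\eta|^{-1}\lesssim\frac{\eta_0}\eta\sum_{\eta_0\le\eta'\le1}
 \operatorname{Im}G''(E+i\eta')+\<H''\>^{-1}.
\]
Each summand is $\prec Y'^2$ because $Y'$ decreases with $\eta$. Operator
monotonicity of the inverse gives $\<H''\>^{-1}\prec\<H'\>^{-1}$. The last
statement follows from the Neumann series.
\end{proof}

\section{Estimates on the Propagator}\label{S:prop}

This section establishes the following a priori bounds. Here $A$ is the Weyl
quantization of $a(\ep x,p)$ with $a\in C_c^\infty(\R^6)$.

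\begin{proposition}\label{P:ap}
For $\Lambda\le R\ll1/\ep$,
\begin{gather}
 \|1_{B_r}Y\|^2\pe r,\qquad\|Yn_1Y\|\pe1,\label{AH}\\
 \|Y\nabla W^{>R}Y\|+\|Y[W^{>R},A]Y\|\pe R^{-\sigma}.\label{far}
\end{gather}
In case (A) we also have $Y^2\pe Y_0^2$ at $\eta=\ep$.
\end{proposition}

By (\ref{AH}), $\|w_yY\|\pe1$. Using (\ref{LP}) with $R=b_1$ we also get
\begin{equation}\label{WY}
 \ep\|WY\|^2\pe b_1^{-2}.
\end{equation}

\subsection{The Averaged Potential}

Let $b\in\{\Lambda,b_1\}$. We can realize $\omega$ as $y_j=y_j'+u_j$, where
$\omega'=\{y'_j\}$ is a Poisson process of intensity $\rho'$ with
$\rho'*\varpi_b=\rho$, and the $u_j$ are independent with density $\varpi_b$.
Let $W_b$ be the average of $W$ over the $u_j$, and let $H_b=H_0+W_b$. In this
subsection and in Section \ref{S:tech}, fields and the functions $n_\ell$ are
built from $\omega'$, and all scales are $\gtrsim\ell_0:=b^{1/2}$. Up to a
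negligible error,
\[
 W_b=\sum_{\ell\ge\ell_0}\ell^{-\beta}f_\ell,\qquad\|W_b\|_\infty\prec b^{-1/2}.
\]
Define $J_\ell(t):=\ell+\ell^2\sqrt{\ep t}$.

\begin{proposition}\label{P:soft}
For $\ell\gtrsim\ell_0$ and arbitrary balls,
\begin{gather}
 \|1_{B_r}Y_b\|^2\prec r,\qquad\|Y_bn_\ell Y_b\|\prec\ell+\ep\ell^3/\eta,\qquad
 \|Y_bf_\ell Y_b\|\prec J_\ell(1/\eta),\label{s1}\\
 \|1_{B_r}\eta G_b^2\,1_{B_1}\|\prec\sqrt r\,(\eta r+b^{-\sigma/2})^{1/6},\label{s2}\\
 \sup_{y,y'}\|w_y(G_b-G_0)w_{y'}\|\prec b^{-c}.\label{s3}
\end{gather}
\end{proposition}

The proof uses an auxiliary dynamics in which the particle cannot turn back. Let
$K=\ep^{-\nu}$ with $\nu>0$ arbitrarily small and $K^{20}\le b^\sigma$. Let $p_0$
lie in a fixed compact subset of $\R^3\setminus\{0\}$, and define
\[
 h(p):=\frac{p_0^2}2+p_0\cdot(p-p_0)+D(p),\qquad D(p):=K^{-4}g\big(K^2(p-p_0)\big),
\]
where $g\in C_c^\infty$ is real and $g(q)=q^2/2$ for $|q|\le1$. Thus $h=H_0$ for
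$|p-p_0|\le K^{-2}$. The Fourier representation of $g$ shows that, for
$L\ge K^3$ and fixed $m\in\R$,
\begin{equation}\label{speed}
 \|\mathsf w^{-m}D\mathsf w^m-D\|\lesssim1/L,\qquad \mathsf w:=\<K(x-x_0)/L\>.
\end{equation}
So for times up to $L$, the evolution generated by $h$ plus any real potential is
bounded in the norm with weight $\mathsf w^{-m}$, provided the center $x_0$ moves
with velocity $p_0$.

\begin{lemma}\label{L:tech}
Let $t\le1/\ep$. Let $\bN$ be a strictly triangular matrix of fixed size whose
entries are sums $\sum_\ell c_\ell f_\ell$ with
$\sum_\ell|c_\ell|J_\ell(t)\lesssim K^{-4}$. If
$i\partial_s\Psi=(h+W_b+\bN)\Psi$ and $\Psi_0$ is deterministic, then
$\bE\|\Psi_s\|^2\le2\|\Psi_0\|^2$ for $0\le s\le t$ and small $\ep$.
\end{lemma}

The proof is postponed to Section \ref{S:tech}.

\begin{proof}[Proof of Proposition \ref{P:soft}]
\emph{Step 1: time evolution.}
Let $\chi(p)$ be a smooth bump of width $K^{-3}$ around $p_0$. Let $f_\ell$ be a
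real field and $\lambda_0=K^{-4}/J_\ell(t)$. Write $\sum_j\lambda^jU_j(s)$ for
the Duhamel series of $e^{-is(H_b+\lambda f_\ell)}$, and $\widetilde U_j$ for the
same terms with $h$ in place of $H_0$. For a deterministic unit vector $\psi$,
the functions
\[
 \Psi_{j,\alpha}=\big(K^3(p-p_0)\big)^\alpha\lambda_0^j\,\widetilde U_j(s)\chi\psi,
 \qquad j\le k,\quad|\alpha|\le k',
\]
solve a system as in Lemma \ref{L:tech}. Indeed, the entries of $\bN$ are
multiples of $(K^3\partial)^\gamma W_b$ with $\gamma\ne0$ and of
$\lambda_0(K^3\partial)^\gamma f_\ell$, and $J_{\ell'}(t)\le2\ell'^2$. Since $k'$
is arbitrary and $H_0=h$ for $|p-p_0|\le K^{-2}$, Duhamel's formula shows that
$(U_j-\widetilde U_j)\chi\psi$ is negligible in mean square. In particular
$\bE\|\lambda_0^jU_j(s)\chi\psi\|^2\lesssim1$.

The operator $\chi(p)1_{|x|\le\ep^{-M}}$ has polynomially bounded
Hilbert--Schmidt norm, and outside this ball the potentials are $O(\ep^{M/2})$ for
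large $M$. Summing over singular vectors, we find that
$(U_0-\widetilde U_0)(s)\chi$ is negligible in operator norm, outside an event of
negligible probability.

In the same way, let $|\lambda|\le\lambda_0/K$ be real and let $k$ be large. Then
the remainder of the Duhamel series after $k$ terms, applied to
$\chi1_{|x|\le\ep^{-M}}$, has norm at most $1$, except with probability as small
a power of $\ep$ as we wish. By unitarity the truncated series is then bounded by
$2$ on this interval of $\lambda$. Markov's inequality
$\|q'\|_\infty\le k^2\|q\|_\infty$, for polynomials of degree $k$ on $[-1,1]$,
bounds its linear coefficient by $CK/\lambda_0$. Now $\chi_0$ is a sum of
$O(K^9)$ bumps and $\nu$ is arbitrary. Hence
\begin{equation}\label{add}
 \sup_{s\le t}\Big\|\int_0^se^{is'H_b}f_\ell\,e^{-is'H_b}ds'\,\chi_0(p)\Big\|
 \prec J_\ell(t).
\end{equation}
Moreover, by (\ref{speed}) and time reversal,
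$1_{B_r}e^{-isH_b}\chi_01_{B_r}$ is negligible for $K^4r\le|s|\le1/\ep$.

\emph{Step 2: spectral projections.}
Put $P_\eta=1(|H_b-E|\le\eta)$ for $\eta<1$, and $P_1=1$. If $\eta$ is below a
small constant, then $(1-\chi_0)P_\eta$ is negligible. To see this, take nested
cutoffs $\chi_j(p)$ that vanish near the energy shell, and let $Z_j=\chi_jP_\eta$.
Up to a negligible error $H_0Z_j-Z_jH_b=-\chi_jW_bZ_{j+1}$. The spectral gap
gives $\|Z_j\|\lesssim\|W_b\|\|Z_{j+1}\|$, and we iterate.

Choose a Schwartz function $F\ge1_{[-1,1]}$ with
$\operatorname{supp}\widehat F\subset[-1,1]$. For $\eta\le1/K$, Step 1 gives
$\|1_{B_r}F((H_b-E)/\eta)1_{B_r}\|\lesssim K^4r\eta$. For larger $\eta$ this is
trivial. Hence $\|1_{B_r}P_\eta\|^2\prec r\eta$.

Next choose a Schwartz function $F$ with $\widehat F=1$ on $[-2,2]$. Then
\[
 P_\eta f_\ell P_\eta=\int\eta F(\eta s)P_\eta e^{isH_b}f_\ell e^{-isH_b}P_\eta\,ds .
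\]
Integrate by parts, and use (\ref{add}) on intervals of length $1/\eta$. This
gives
\[
 \|P_\eta f_\ell P_\eta\|\prec\eta\ell+\ell^2\sqrt{\ep\eta}.
\]
(For $\eta\ell\ge1$ this already follows from (\ref{sup}).) The function $n_\ell$
is dominated by $\sum_{k\ge0}2^{-k(3+\sigma)}$ times sums of the form (\ref{low})
at scale $2^k\ell$. Therefore
$\|P_\eta n_\ell P_\eta\|\prec\eta\ell+\ep\ell^3$. Finally, for
$\eta\le\eta'\le\eta''$,
\[
 \|P_{\eta'}f_\ell P_{\eta''}\|\prec J_\ell(1/\eta)\sqrt{\eta'\eta''}.
\]
If $\eta''\le\ep\ell^2$, this follows from the bound on
$P_{\eta''}f_\ell P_{\eta''}$. Otherwise it follows from
$|f_\ell|\lesssim n_\ell+\ep\ell^3$ and the Schwarz inequality. A dyadic
decomposition of $Y_b$ now proves (\ref{s1}). In particular
$\|Y_b\nabla W_bY_b\|\prec b^{-\sigma/2}$.

\emph{Step 3: proof of (\ref{s2}) and (\ref{s3}).}
Let $e_1,e_2$ be orthonormal and orthogonal to the line through the centers of
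the two balls. Let $x_1,x_2$ be the corresponding coordinates, vanishing on that
line. Then
\[
 G_b^2p_i=i[x_i,G_b]-iG_b^2(\partial_iW_b)G_b .
\]
Let $\varphi$ be a unit vector supported in $B_1$, and let $\varphi_0$ be the
average of its translates over a square of side $L$ in the plane of $e_1,e_2$.
Then $\varphi=\varphi_0+p_1\varphi_1+p_2\varphi_2$, with $\|\varphi_0\|\lesssim1/L$,
$\|\varphi_i\|\lesssim L$, and all supports in a ball of radius $3L$. By
(\ref{s1}),
\[
 \|1_{B_r}\eta G_b^2\varphi\|\prec\sqrt r\,\big(L^{-1/2}+L^{5/2}(\eta r+b^{-\sigma/2})\big).
\]
Optimizing in $L\ge1$ gives (\ref{s2}). The same bound holds for $G_0$.

For $\eta\ge b^{-1/8}$ we have $\|G_b-G_0\|\prec b^{-1/4}$. Integrating
(\ref{s2}) in $\eta$ shows that $\|1_{B_1}(G_b-G_0)1_{B_1'}\|\prec b^{-c}$ for all
$\eta$. To obtain (\ref{s3}), apply this within distance $L$ of $y$ and $y'$, use
$\|1_{|x-y|>L}w_yY_b\|\prec L^{-\sigma/4}$ for the rest, and take for $L$ a small
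power of $b$.
\end{proof}

\subsection{Restoring the Obstacles}

We use the matrix Bernstein inequality \cite[Theorem 1.6]{Tr}. It states that, for
independent centered $n\times n$ matrices with $\|A_j\|\le a$ and
$\|\sum\bE A_j^*A_j\|,\|\sum\bE A_jA_j^*\|\le v$,
\[
 \mathbf P\Big(\Big\|\sum A_j\Big\|\ge s\Big)\le2n\exp\big(-s^2/(2v+2as/3)\big).
\]
Our operators contain a factor $Y_b$ next to a decaying function. They can thus be
compressed to a fixed subspace of polynomial dimension with an error as small a
power of $\ep$ as we wish. So the inequality gives $\|\sum A_j\|\prec a+\sqrt v$.

\begin{lemma}\label{L:par}
Let $\eta\ge\ep b^2$. Then $\|Y_b^{-1}GY_b^{-1}\|\prec1$. For every $x$ at
distance at least $4b$ from $\omega$,
\begin{equation}\label{void}
 \|Y_b^{-1}(G-G_b)w_x\|\prec b^{-c}.
\end{equation}
\end{lemma}
\begin{proof}
Condition on $\omega'$. Then $H=H_b+\sum_j\widetilde V_j$, where the potentials
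$\widetilde V_j=V_{y_j}-(V*\varpi_b)_{y_j'}$ are independent and centered, and
\[
 |\widetilde V_j(x)|\lesssim\<x-y_j\>^{-1-\sigma}\min\big(1,b/|x-y_j|\big).
\]
Let $M_j=Y_b\widetilde V_jY_b$. Since $\|w_{y_j}Y_b\|\prec1$, we have
$M_j^2\prec Y_b\widetilde V_j^2w_{y_j}^{-2}Y_b$. Averaging over $u_j$ and using
(\ref{s1}),
\begin{equation}\label{var}
 \Big\|\sum_j\bE M_j^2\Big\|\prec b^{-1-\sigma}\|Y_bn_bY_b\|\prec b^{-\sigma}.
\end{equation}

Link two points of $\omega'$ if they are within distance $6b$, and call the
connected components clusters. The probability that some cluster has more than
$N$ points is $O(\ep^{N/2-C})$, so we may assume that cluster sizes are bounded.
For a cluster $\mathsf c$, let $M_{\mathsf c}$, $\widetilde V_{\mathsf c}$ and
$w_{\mathsf c}$ be the sums of $M_j$, $\widetilde V_j$ and $w_{y_j}$ over it.
Write $\widetilde V_{\mathsf c}=w_{\mathsf c}v_{\mathsf c}w_{\mathsf c}$. The
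averaged potentials contribute only $O(b^{-\sigma/2})$ to $v_{\mathsf c}$. By
Lemma \ref{L:few} and (\ref{s3}), $1+w_{\mathsf c}G_bw_{\mathsf c}v_{\mathsf c}$
therefore has a bounded inverse. Hence
\[
 \cT_{\mathsf c}:=M_{\mathsf c}(1+\Theta_bM_{\mathsf c})^{-1}
 =M_{\mathsf c}-M_{\mathsf c}\Theta_b(1+M_{\mathsf c}\Theta_b)^{-1}M_{\mathsf c},
\]
where both inverses have norm $\prec1$. By (\ref{var}), the sums of
$\bE\cT_{\mathsf c}$, $\bE\cT_{\mathsf c}^*\cT_{\mathsf c}$ and
$\bE\cT_{\mathsf c}\cT_{\mathsf c}^*$ over any family $\mathcal F$ of clusters have
norm $\prec b^{-\sigma}$.

Let $A_{\mathsf c}$ be $M_{\mathsf c}$ or $\cT_{\mathsf c}$. Let $L_1,L_2$ have norm
$\prec1$ and be independent of the clusters in $\mathcal F$. The Bernstein
inequality gives
\begin{equation}\label{bern}
 \Big\|\sum_{\mathsf c\in\mathcal F}L_1A_{\mathsf c}L_2\Big\|
 \prec\max_{\mathsf c\in\mathcal F}\sup_u\|L_1A_{\mathsf c}L_2\|+b^{-\sigma/2}.
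\end{equation}
In particular $\|\sum_{\mathcal F}A_{\mathsf c}\|\prec1$. If $x$ is at distance at
least $3b$ from the points $y_j'$ of $\mathcal F$, then (\ref{s3}) gives
$\|w_xG_bw_{\mathsf c}\|\prec b^{-c}$. So (\ref{bern}) also yields
\begin{equation}\label{offd}
 \Big\|w_xY_b\Theta_b\sum_{\mathcal F}A_{\mathsf c}\Big\|
 +\Big\|\sum_{\mathcal F}A_{\mathsf c}\,\Theta_bY_bw_x\Big\|\prec b^{-c}.
\end{equation}

Put $M=\sum M_{\mathsf c}$ and $\cT=\sum\cT_{\mathsf c}$. Then
$Y_b(H-z)Y_b=\Theta_b^{-1}+M$, and
\[
 (\Theta_b^{-1}+M)(\Theta_b-\Theta_b\cT\Theta_b)=1-\mathcal R\Theta_b,\qquad
 \mathcal R:=\sum_{\mathsf c\ne\mathsf c'}M_{\mathsf c}\Theta_b\cT_{\mathsf c'} .
\]
The operator $\mathcal R$ is four times the average, over all families
$\mathcal F$, of $\sum_{\mathsf c\in\mathcal F}M_{\mathsf c}L_2$ with
$L_2=\Theta_b\sum_{\mathsf c'\notin\mathcal F}\cT_{\mathsf c'}$. By (\ref{offd}),
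$\sup_u\|M_{\mathsf c}L_2\|\prec b^{-c}$ for $\mathsf c\in\mathcal F$. We apply
(\ref{bern}) once more and average over $\mathcal F$ in every $L^q(\mathbf P)$.
This gives $\|\mathcal R\|\prec b^{-c}$ and proves the first claim. The second
follows from $G-G_b=-GY_b^{-1}M\Theta_bY_b$ and (\ref{offd}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:ap}]
Take $b=\Lambda$. It suffices to consider $\eta=\ep$. Lemmas \ref{L:par} and
\ref{L:comp} give $Y^2\pe Y_b^2$, so (\ref{AH}) follows from (\ref{s1}).

Let $f_\ell$ be a field of $\omega$ with $\ell\ge b$. We claim that
$\|Y_bf_\ell Y_b\|\prec\ell^2$. For $\ell\ge1/\ep$ this follows from (\ref{sup}).
Otherwise the average of $f_\ell$ over the $u_j$ is a field of $\omega'$, to which
(\ref{s1}) applies. The fluctuation is covered by the Bernstein inequality with
$a\prec\ell$ and $v\prec\ell\|Y_bn_\ell Y_b\|\prec\ell^4$. Summing over $\ell>R$
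gives the first part of (\ref{far}).

The operator $A$ is a superposition, with rapidly decaying weight, of the
unitaries $\mathsf U=e^{i(\ep k\cdot x+v\cdot p)}$. We may restrict to
$|k|,|v|\le b^{\sigma/4}$. We have
$[W^{>R},\mathsf U]=(W^{>R}-W^{>R}(\cdot+v))\mathsf U$ and
\[
 \mathsf UH_b\mathsf U^*-H_b=-\ep k\cdot p+\ep^2k^2/2+W_b(\cdot+v)-W_b .
\]
Lemma \ref{L:comp} with $\eta_0=\ep b$ gives $\|Y_b^{-1}\mathsf UY_b\|\pe1$. This
proves the second part of (\ref{far}).

Finally let $\beta=2$ and $\eta=\ep\Lambda^2$. Using (\ref{s1}) for $\ell\le\ell_*$
and (\ref{sup}) for larger $\ell$, we get $\|Y_bW_bY_b\|\prec\Lambda^{-1/2}$. By
Lemma \ref{L:comp}, $Y_0^2\prec Y_b^2$ at this $\eta$, so
$\|Y_0W_bY_0\|\le1/2$. A second application of that lemma gives $Y_b^2\pe Y_0^2$
at $\eta=\ep$.
\end{proof}

\section{Proof of the Technical Estimate}\label{S:tech}

We now prove Lemma \ref{L:tech}. Normalize $\|\Psi_0\|=1$ and set
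\[
 \kappa=K^{-2},\quad J_\ell=J_\ell(t),\quad\bar\ell=\min(\ell,t),\quad
 \mathsf m=\sup_{s\le t}\bE\|\Psi_s\|^2,\quad\<M\>_s=\bE\<\Psi_s,M\Psi_s\>.
\]
Since $\bN$ is strictly triangular, of size $k$ say, the Duhamel series in $\bN$
terminates. The evolution is thus bounded by
$\mathcal P:=(1+t\|\bN\|_\infty)^k$, whose moments are polynomial in $1/\ep$.

Call $\phi=\kappa\bar\ell J_\ell^{-1}f_\ell$ a \emph{normalized field}. By
(\ref{sup}), $\|\phi\|_\infty\prec\kappa$. A \emph{monomial} is an operator
\[
 M=\phi_1(x+u_1p_0)\cdots\phi_n(x+u_np_0)\,\tau_v,\qquad n\ge1,\quad u_i\ge0,
\]
multiplied by a constant matrix of norm at most $1$. Let $\mathcal M_j$ be the
class of monomials with $n\le j$, $|v|\le jK^3$, scales at least $\ell_0/C_j$, and
profiles in a bounded set that depends on $j$. We choose these classes so that the
operations below lead from $\mathcal M_j$ into $\mathcal M_{j+1}$. Let $a_j$ be the
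best constant such that
\[
 |\<M\>_s|\le a_j\,\mathsf m\,\bar\ell/t\qquad(M\in\mathcal M_j,\ s\le t),
\]
where $\ell$ is the smallest scale in $M$. We will show that
\begin{equation}\label{rec}
 a_j\le1+K^{-1/2}a_{j+1}.
\end{equation}
Trivially $a_j\le\ep^{-2}$, so finitely many iterations give $a_1\le2$. Then
\[
 \frac d{ds}\bE\|\Psi_s\|^2=\<i(\bN^*-\bN)\>_s\lesssim\kappa\,\mathsf m/t ,
\]
and hence $\mathsf m\le2$, as claimed.

If $\ell\ge t$, the bound (\ref{rec}) follows from the supremum norms. Let
$\ell<t$.

\subsection{Two comparable scales}

Suppose that a second factor of $M$ has scale at most $K\ell$. We claim that, for a
normalized field $\phi$ of any scale $\ell$,
\begin{equation}\label{sq}
 \bE\|\phi(x+up_0)\Psi_s\|^2\prec\kappa(1+a_{j+1})\,\mathsf m\,\bar\ell/t .
\end{equation}
If $\ell\ge t$ or $\ep\ell^3\ge1$, this follows from (\ref{sup}). Otherwise a ball
of radius $\ell$ contains $O_\prec(1)$ points. So
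$|f_\ell|^2\prec\sum_i|f((x-y_i')/\ell)|^2$ up to a negligible error. We apply
(\ref{low}) and the definition of $a_{j+1}$. Since
$\sum_{\ell'\gtrsim\ell}(\ell/\ell')^3J_{\ell'}\lesssim J_\ell$, the left side of
(\ref{sq}) is
\[
 \prec\frac{\kappa^2\ell^2}{J_\ell^2}\,\mathsf m
 \Big(\frac{a_{j+1}J_\ell}{\kappa t}+\ep\ell^3+\frac{\ell^3}{t^3}\Big).
\]
This proves (\ref{sq}), because $J_\ell\ge\ell$ and $J_\ell^2\ge\ep t\ell^4$.

We bound the remaining factors of $M$ in supremum norm and use the Schwarz
inequality. This gives
$|\<M\>_s|\prec\kappa K^{1/2}(1+a_{j+1})\mathsf m\ell/t$, which is sufficient for
(\ref{rec}).

\subsection{An isolated smallest scale}

Now suppose that all other factors have scale greater than $K\ell$. Let $M_u$ be
$M$ with $x$ replaced by $x+up_0$, and let $r=\min(K\ell,s)$. Then
\begin{equation}\label{lag}
 \<M\>_s=\<M_r\>_{s-r}+\int_0^r\big\<i[D,M_u]+i[W_b,M_u]
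 +i(\bN^*M_u-M_u\bN)\big\>_{s-u}\,du .
\end{equation}

Up to a negligible error, $D$ is a superposition of translations by at most $K^3$.
Commuting these through $M_u$ produces finite differences of its factors. So
$[D,M_u]$ is a superposition of monomials with the same scales and total weight
$O(K^{-2}/\ell)$. It contributes $O(K^{-1}a_{j+1}\mathsf m\ell/t)$ to (\ref{lag}).

In $[W_b,M_u]$ the monomial is multiplied by $W_b-W_b(\cdot+v)$. Like an entry of
$\bN$, this has the form $\sum c_{\ell'}f_{\ell'}$ with
$\sum|c_{\ell'}|J_{\ell'}\lesssim\kappa^2$. The remaining terms of the integrand
are therefore bounded by
\[
 \sum_{\ell'}\frac{|c_{\ell'}|J_{\ell'}}{\kappa\bar\ell'}\;a_{j+1}\mathsf m\,
 \frac{\min(\ell,\bar\ell')}t\lesssim\kappa\,a_{j+1}\mathsf m/t .
\]
They too contribute $O(K^{-1}a_{j+1}\mathsf m\ell/t)$.

It remains to show that $\<M_r\>_{s_0}$ is negligible, where $s_0=s-r$. Write
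$M_r=\kappa\ell J_\ell^{-1}f_\ell(x+up_0)M'$ with $u\ge r$. By (\ref{Mecke}) we have
to estimate
\begin{equation}\label{bdry}
 \int\rho'(y)\,\bE\Big\<\Psi^y_{s_0},f\Big(\frac{x+up_0-y}\ell\Big)M'^y\Psi^y_{s_0}\Big\>dy .
\end{equation}
Write $f=\Delta^N\widetilde f$ and integrate by parts in $y$. A derivative of
$\rho'$ gains a factor $\ell/\ell_*\le1/\Lambda$, and a derivative of $M'^y$ gains
$1/K$. If $s_0=0$, then $\Psi^y_{s_0}$ does not depend on $y$ and we are done.
Otherwise $r=K\ell$. We claim that, with $x_0=y-up_0$ and $m=m(\alpha)$ large,
\begin{equation}\label{smooth}
 \big\|\<(x-x_0)/\ell\>^{-m}\partial_y^\alpha\Psi^y_{s_0}\big\|
 \lesssim\mathcal P\,r^{-|\alpha|}.
\end{equation}

Indeed, $\partial_y^\alpha\Psi^y_{s_0}$ is a sum of time ordered integrals with
insertions at times $s'\le s_0$. An insertion that carries $\gamma\ne0$
derivatives is bounded by $C\<x-y\>^{-1-|\gamma|}$. Put
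\[
 L=r+s_0-s',\qquad \mathsf w_{s'}=\big\<K\big(x-x_0+(s_0-s')p_0\big)/L\big\>.
\]
The center of this weight is at distance at least $|p_0|L$ from $y$. So either
$|x-y|\gtrsim L$ or $\mathsf w_{s'}\gtrsim K$. The insertion is therefore bounded by
$CL^{-1-|\gamma|}\mathsf w_{s'}^{m_0}$ for a large $m_0$, and
$\int L^{-1-|\gamma|}ds'\lesssim r^{-|\gamma|}$. In the frame moving with velocity
$p_0$ the weight increases with $s'$. Hence (\ref{speed}) carries the weights from
each insertion to the next, and from the last one to time $s_0$. Each term contains
at most $k$ factors of $\bN$ in total. This proves (\ref{smooth}).

The function $\widetilde f$ absorbs the weights in (\ref{smooth}), so a derivative
of $\Psi^y$ also gains $1/K$. As $N$ is arbitrary, (\ref{bdry}) is negligible.
This proves (\ref{rec}) and Lemma \ref{L:tech}. \qed

\section{Error Estimate}\label{S:err}

We now show that the wave near an obstacle is the scattering state generated by
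the wave without that obstacle. Let $\Lambda\ll R'\ll b_1$, and put
\[
 V'=\zeta(\cdot/R')V,\qquad \bB_y=B(y,2R'),\qquad
 e_q^+=\big(1+G_0(q^2/2+i0)V'\big)^{-1}e^{iq\cdot x}.
\]
Let $\Omega$ be the operator that maps $e^{iq\cdot x}$ to $\chi_0(q)e^+_q$, and let
$\Omega_y$ be its translate by $y$. From now on we move $\psi_0$ by a uniform
rotation followed by a translation that is uniform in $B(0,\ell_*/10)$. This
motion is independent of the obstacles, and $\bE$ includes the average over it.

\begin{proposition}\label{P:err}
Assume (A), (B) or (C), and let $u=G(E+i\ep)\psi_0$. Then
\[
 \bE\int_IdE\int_{|y|\le\ell_*}\varrho\,
 \big\|1_{\bB_y}\<x-y\>^{-2}(u^y-\Omega_yu)\big\|^2dy\pe R'^{-\sigma/2}.
\]
\end{proposition}

The proof rests on three lemmas. The first removes the tail of the added obstacle.
The other two bound the amplitude for returning to it.

\begin{lemma}\label{L:tail}
Let $\Lambda\ll R'$. The operator $1+GV'_y$ has an inverse on $L^2(\bB_y)$ of norm
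$\pe R'^C$. For every $u\in L^2$, with $u_y=(1+GV_y)^{-1}u$ and
$u_y'=(1+GV'_y)^{-1}u$,
\[
 \int\rho\,\|\<x-y\>^{-2}u_y\|^2dy\pe\ep\|u\|^2,\qquad
 \int\rho\,\|\<x-y\>^{-2}(u_y-u'_y)\|^2dy\pe\ep R'^{-\sigma/2}\|u\|^2 .
\]
\end{lemma}

\begin{lemma}\label{L:ms}
For $E\in I$, $z=E+i\ep$ and $r\ge1$,
\[
 \av_{|x|\le\ell_*}\bE\|1_{B(x,r)}(G-G_0)1_{B(x,r)}\|^2\pe r^C\ep^c .
\]
\end{lemma}

\begin{lemma}\label{L:pow}
Assume (B), and let $z=E+i\ep$ and $1\le r\le b_1$. Then
\[
 \|1_{B(x,r)}(G-G_0)1_{B(x,r)}\|\pe r^Cb_1^{-c}
\]
simultaneously for all $E\in I$ and all $|x|\le\ell_*$ at distance at least $7b_1$
from $\omega$.
\end{lemma}

We will also use two consequences of (\ref{AH}) and (\ref{ell}):
\begin{equation}\label{pt}
 \|1_{B_r}G\delta_x\|^2\pe r,\qquad\|G\delta_x\|^2\pe1/\eta .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:err}]
Note that $\ep\|u\|^2\le\|Y\psi_0\|^2$ and $\int_I\|Y\psi_0\|^2dE\lesssim|\log\ep|$.
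By Lemma \ref{L:tail} we may replace $u^y=(1+GV_y)^{-1}u$ by $(1+GV_y')^{-1}u$.

Call $(y,E)$ bad if $\|1_{\bB_y}(G-G_0)1_{\bB_y}\|>b_1^{-c}$, where $c$ is half the
exponent in Lemma \ref{L:pow}. If $(y,E)$ is not bad, we may replace $G$ by $G_0$
with an error $\pe R'^Cb_1^{-c}\|1_{\bB_y}u\|$. If it is bad, the error is
$\pe R'^C\|1_{\bB_y}u\|$. We claim that
\begin{equation}\label{bad}
 \bE\int_IdE\int_{|y|\le\ell_*}\ep\,1_{\rm bad}\|1_{\bB_y}u\|^2dy\pe R'^C/b_1 .
\end{equation}

In case (B), a bad $y$ lies within $7b_1$ of an obstacle. The inner integral is
then at most $\ep b_1^C\<u,n_1u\>\pe\ep b_1^C\|Y\psi_0\|^2$, and (\ref{bad})
follows.

In the other two cases, Lemma \ref{L:ms} shows that for each $E$ the expected
fraction of bad $y$ is at most $1/b_1$. Let $\gamma(p)$ be the spherical mean of
$|\widehat\psi_0|^2$. The average of $|\psi_0\>\<\psi_0|$ over the motions is at
most $C\ell_*^{-3}\gamma(p)$. So the average of $|u(x)|^2$ is at most
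$C\ell_*^{-3}\|\gamma^{1/2}G^*\delta_x\|^2$. In case (C) this is
$\pe\ell_*^{-3}/\ep$ by (\ref{pt}), which gives (\ref{bad}). In case (A),
(\ref{ell}) and Proposition \ref{P:ap} give
\[
 \|\gamma^{1/2}G^*\delta_x\|^2\pe1+\|Y_0\gamma^{1/2}\|^2
 =1+\sup_p\frac{\gamma(p)}{|p^2/2-z|}.
\]
Let $\gamma_k$ be the supremum of $\gamma$ on $\{k\ep\le p^2/2\le(k+1)\ep\}$. The
integral of the right side over $I$ is $\lesssim1+|\log\ep|\sum_k\gamma_k$. By
(\ref{data}), $\sum_k\gamma_k\lesssim\int(\gamma/\ep+|\gamma'|)\,d|p|\lesssim1/\ep$.
Again (\ref{bad}) follows.

Finally, for the translates $S_y$ of an operator $S$, Plancherel's formula gives
\begin{equation}\label{Pl}
 \int\|1_{\bB_y}S_yu\|^2dy=(2\pi)^{-3}\int\|1_{\bB_0}Se^{iq\cdot x}\|^2|\widehat u(q)|^2dq .
\end{equation}
For $S=(1+G_0(z)V')^{-1}-\Omega$, Lemma \ref{L:few} and the explicit kernel of
$G_0$ give $\|1_{\bB_0}Se^{iq\cdot x}\|\lesssim R'^C|q^2/2-z|$. Since
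$(H_0-z)u=\psi_0-Wu$, the last error is $\pe R'^Cb_1^{-2}$ by (\ref{WY}).
\end{proof}

\subsection{Proof of Lemma \ref{L:tail}}

Let $Z=V'+\lambda(V-V')$ with complex $|\lambda|\le R'^{\sigma/4}$. Then
\[
 |\partial^\alpha Z|\lesssim\<x\>^{-1-3\sigma/4-|\alpha|},\qquad
 |Z-V|\lesssim R'^{-\sigma/4}w_0^2 .
\]
By (\ref{AH}) for $H^y$ and the Neumann series, $(H+Z_y-z)^{-1}$ is analytic in
$\lambda$, and its norm between the weights $w_y$ is $\pe1$. For $\lambda=0$ this
gives the first statement. Put $u_y=(1+GZ_y)^{-1}u$. It suffices to prove the first
integral bound uniformly in $\lambda$, since the second then follows from the
Schwarz lemma.

For a dyadic cube $Q$ with side $\ell$ and center $y_Q$, put
\[
 d_Q=\<(x-y_Q)/\ell\>,\quad\|v\|_Q=\|d_Q^{-3/2-\sigma/4}v\|,\quad
 Z_Q=\big(1-\zeta(\tfrac{\cdot-y_Q}{\ell})\big)Z_{y_Q},\quad u_Q=(1+GZ_Q)^{-1}u .
\]
By (\ref{AH}), the norm of $G$ between the weights $d_Q^{-1/2-\sigma/4}$ is at most
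$M\ell$, with $M\pe1$. Let $\ell_1$ be a large enough power of $2M$. For
$\ell\ge\ell_1$, the Neumann series gives the same bound, up to a factor $2$, for
$(H+Z_Q-z)^{-1}$.

If $Q'$ is a child of $Q$, then
$|Z_{Q'}-Z_Q|\lesssim\ell^{-1-3\sigma/4}d_Q^{-2-3\sigma/4}$. Since
$u_{Q'}-u_Q=-(H+Z_{Q'}-z)^{-1}(Z_{Q'}-Z_Q)u_Q$, we get
\[
 \|u_{Q'}-u_Q\|_Q\lesssim M\ell^{-3\sigma/4}\|u_Q\|_Q .
\]
Moreover $\sum_{Q''}\|v\|_{Q''}^2\lesssim\|v\|_Q^2$, where the sum runs over the
descendants of $Q$ of any one given size.

Start from a cube $Q_0\supset\operatorname{supp}\rho$ so large that
$\|u_{Q_0}\|\le2\|u\|$. Let $\alpha_\ell^2$ be the sum of $\|u_Q\|_Q^2$ over its
descendants of side $\ell$. Telescoping gives
\[
 \alpha_\ell\le C\|u\|+CM\sum_{\ell'>\ell}\ell'^{-3\sigma/4}\alpha_{\ell'},
\]
and so $\alpha_{\ell_1}\lesssim\|u\|$. For $y$ in a cube $Q$ of side $\ell_1$ we have
$u_y-u_Q=-(H+Z_y-z)^{-1}(Z_y-Z_Q)u_Q$. Hence
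$\|\<x-y\>^{-2}u_y\|\pe\|u_Q\|_Q$, and integration over $y$ finishes the proof.
\qed

\subsection{Proof of Lemma \ref{L:ms}}

We use auxiliary scales $\Lambda\ll R_1\ll R_2\ll L_1\ll L_2\ll1/\ep$ that depend
only on $V$. We may assume $r\le R_1$.

Let $\cD=G-G_0$. Its kernel is symmetric and bounded by $O_\prec(1)$ at $\eta=1$.
By (\ref{pt}) the kernels of $G^2$ and $G_0^2$ are $\pe1/\eta$. Hence
$|\cD(x,x')|\pe1$ for all $\eta$. Since $(H_0-z)\cD=-WG$, the kernel is also
H\"older continuous of order $1/2$, with norm $\pe1$. Approximating $\delta$
functions by bumps whose width is a small power of $\ep$, we see that it suffices to
prove
\[
 \av_x\bE|(\varphi'_x,\cD\varphi_x)|^2\pe r^C\ep^c .
\]
Here $\varphi_x,\varphi'_x$ are the translates by $x$ of two smooth functions
supported in $B(0,r)$ with $H^1$ norm at most $1$.

At $\eta=1/L_1$ this bound follows from (\ref{LP}) and (\ref{CT}), because there is
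no obstacle within distance $L_2$ of $x$ with probability $1-O(\ep L_2^3)$. We
integrate $\partial_z\cD=G^2-G_0^2$ from there. It remains to prove, for
$\ep\le\eta\le1/L_1$, that
\begin{equation}\label{goal}
 \av_x\bE|h(x)|^2\pe r^C\ep^c,\qquad h(x):=\eta\,(\varphi'_x,G^2\varphi_x).
\end{equation}
The corresponding bound for $G_0$ is contained in Step 3 below, with $W=0$.

\emph{Step 1: the kernel is almost translation invariant.}
Suppose that there is no obstacle within distance $L_2^{10}$ of a point $m$. Let
$\mathcal A=\zeta_m\cD\zeta_m$ with $\zeta_m=\zeta((\cdot-m)/L_2)$. By (\ref{pt}),
(\ref{LP}) and Caccioppoli's inequality,
\[
 \|\mathcal A\|_\HS\pe L_2^2,\qquad
 \|(H_0-z)\mathcal A\|_\HS+\|\mathcal A(H_0-z)\|_\HS\pe L_2 .
\]
The function $F(y)=\mathcal A(y+a,y)$ satisfies
$|\widehat F(q)|\lesssim\int|\widehat{\mathcal A}(k+q,k)|dk$. Using the two energies
as coordinates, we find
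\[
 \int\frac{dk}{\big(|k^2/2-E|+|(k+q)^2/2-E|+1/L_2\big)^2}\lesssim\frac{\log L_2}{|q|}.
\]
The Schwarz inequality now gives $\int|q||\widehat F(q)|^2dq\pe L_2^2$. Hence
$\int|F(y+v)-F(y)|^2dy\pe|v|L_2^2$. Averaging over $m$ in any ball of radius at least
$\ell_*$, we obtain
\begin{equation}\label{ti}
 \av_m\bE|\cD(m+v+a,m+v)-\cD(m+a,m)|^2\pe L_2^{-1/2}\qquad(|a|,|v|\le L_2^{1/2}).
\end{equation}
By Cauchy's formula the same holds for $\eta\,\partial_z\cD$. Let $\bar h(x)$ be the
mean of $h$ over $B(x,L_1)$. Then $\av\bE|h-\bar h|^2\pe r^CL_2^{-1/2}$.

\emph{Step 2: one obstacle hardly changes $\bar h$.}
We have $(G^y)^2-G^2=-(G^y)^2V_yG-G^yV_yG^2$. By (\ref{AH}), the part of $V_y$
outside $B(y,L_1^{1/3})$ changes $h$ by $O_\pe(r^CL_1^{-\sigma/6})$. For the part
inside, (\ref{pt}) gives
\[
 \av_{x'\in B(x,L_1)}\|1_{B(y,L_1^{1/3})}G\varphi_{x'}\|^2\pe r^CL_1^{-3}\cdot L_1\cdot L_1,
\]
and the same holds for $G^y\varphi'_{x'}$. Hence $|\bar h^y-\bar h|\pe r^CL_1^{-c}$.

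\emph{Step 3: the dilation identity.}
Let $\mathsf D$ be the generator of dilations about $x$, and let $\xi$ be the
position relative to $x$. Then
\[
 2zG^2=i[\mathsf D,G]-2G+G(2W+\xi\cdot\nabla W)G .
\]
Multiply by $\eta$, take the matrix element, and split $W$ by (\ref{LP}) with
$R=R_1$. From $\xi G=G\xi-iGpG$ we get $\eta\|Y^{-1}\xi G\varphi_x\|\pe r^C$. So
(\ref{far}) bounds the term with $\xi\cdot\nabla W^{>R_1}$ by $r^CR_1^{-\sigma}$. The
first two terms and the term with $2W$ are $\pe r^C(R_1^{-1}+\eta R_1^C)$. With
$u=G\varphi'_x$, $v=G\varphi_x$ and $F_y=\nabla V^{\le R_1}_y$, we are left with
\[
 2z\,h(x)=\sum_j\eta(y_j-x)\cdot(u,F_{y_j}v)+O_\pe(r^CR_1^{-\sigma}).
\]

Multiply this by the complex conjugate of $\bar h(x)$ and apply (\ref{Mecke}). By
(\ref{CT}), only $|y-x|\le\Lambda/\eta$ matters. We use Step 2 and Lemma
\ref{L:tail} with $R'=R_2$, noting that $\ep\|u\|\|v\|\pe r^C$. Up to an error
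$\pe r^CR_1^C(L_1^{-c}+R_2^{-\sigma/4})$, it then suffices to bound
\begin{equation}\label{Kint}
 \av_x\bE\Big|\int\rho(y)\,\eta(y-x)\cdot(u,\mathcal K_yv)\,dy\Big|,\qquad
 \mathcal K_y:=(1+V'_yG)^{-1}F_y(1+GV'_y)^{-1}.
\end{equation}
Here $V'$ is cut off at $R_2$, and $\mathcal K_y$ is regarded as an operator on
$L^2(B(y,2R_2))$. Its norm is $\pe R_2^C$.

\emph{Step 4: cancellation.}
Insert $1=\int\varpi_{L_1}(y-m)dm$ in (\ref{Kint}). Let $G_m$ be the convolution with
the even kernel $G_0(a)+\cD(m+a/2,m-a/2)$. Call $m$ good if $G-G_m$ has norm at most
$L_2^{-1/8}$ on $L^2(B(m,2L_1))$. By (\ref{ti}), the expected fraction of $m$ that are
not good is $\pe L_1^CL_2^{-1/4}$.

For good $m$ we replace $G$ by $G_m$ in $\mathcal K_y$, at the cost of
$R_2^CL_2^{-1/8}$. The new operators $\mathcal K_{m,y}$ are the translates of one
operator, which equals its transpose and is odd under $x\mapsto-x$. But the transpose
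of a convolution operator equals its reflection. Hence
\[
 \int\mathcal K_{m,y}\,dy=0 .
\]
For the weight $q(y)=\rho(y)\eta(y-x)\varpi_{L_1}(y-m)$ it follows that
\[
 \Big\|\int q(y)\cdot\mathcal K_{m,y}\,dy\Big\|\pe R_2^C\|\nabla q\|_\infty\pe R_2^C\ep L_1^{-4}.
\]
So the contribution of a given $m$ is
\[
 \pe R_2^C\ep L_1^{-3}\big(L_1^{-1}+1_{\{m\text{ not good}\}}\big)
 \|1_{B(m,2L_1)}u\|\,\|1_{B(m,2L_1)}v\| .
\]
By (\ref{pt}), the integral over $x$ of the product of the last two factors is
$\pe r^CL_1^3/\eta$. Thus (\ref{Kint}) is $\pe r^CR_2^C/L_1$. This proves
(\ref{goal}). \qed

\subsection{Proof of Lemma \ref{L:pow}}

A tail with $\beta<2$ lets us create macroscopic potentials by moving the obstacles
very slightly. We use them to give random phases to the waves that leave a point in
different directions. Put $b=b_1$ and
\[
 \eta_1=\ep b^2,\quad z_1=E+i\eta_1,\qquad
 r_1=\frac1{\ep b^3},\quad r_2=\frac\Lambda{\ep b^{5/2}},\quad r_3=\frac\Lambda{\eta_1}.
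\]
Fix balls $B,B'$ of radius $2$ near $x$, where $B'$ has center $x'$. We work on the
event that $x'$ is at distance at least $5b$ from $\omega$. By (\ref{void}) and
(\ref{s3}), $G(z_1)$ agrees with $G_0(z)$ between these balls up to
$O_\prec(b^{-c})$. So it suffices to compare $G(z)$ with $G(z_1)$.

Tile $\R^3$ by cubes $Q$ of side $r_1$. Call $Q$ \emph{active} if its distance from
$x'$ lies between $r_2$ and $r_3$. For such a cube,
\begin{equation}\label{flux}
 \|1_{5Q}G(z_1)1_{B'}\|\prec\sqrt{r_1}\,b^{-c}.
\end{equation}
Indeed, by (\ref{void}) we may replace $G$ by $G_b$. At $\eta=\ep b^{5/2}$ this block
of $G_b$ is negligible by (\ref{CT}), and we integrate (\ref{s2}) from there down to
$\eta_1$.

Let $\vartheta_Q\ge0$ be smooth bumps, equal to $1$ on $3Q$ and supported in $5Q$.
Let $s_Q$ be independent standard Gaussians, and define
\[
 H_s=H+\Pi,\qquad\Pi:=\frac\Lambda{r_1}\sum_{Q\text{ active}}s_Q\vartheta_Q .
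\]
We may assume $|s_Q|\le\Lambda$.

\emph{Step 1: $H_s$ comes from a displaced configuration.}
For a suitable constant $c_1$, the vector field
$\xi_0=c_1\varrho^{-1}\nabla(|\cdot|^{\beta-4}*\Pi)$ solves
$\varrho c_0|\cdot|^{-\beta}*\operatorname{div}\xi_0=\Pi$. It satisfies
$|\partial^\alpha\xi_0|\pe b^C\ep^{2-\beta+|\alpha|}$ everywhere, and
\[
 |\partial^\alpha\xi_0(y)|\pe\frac{r_3^3}{\ep r_1}|y-x'|^{\beta-5-|\alpha|}
 \qquad\text{for }|y-x'|\ge1/\ep .
\]
Let $\xi=\zeta(\ep(\cdot-x'))\xi_0$ and $\Phi=(\mathrm{id}+\xi)^{-1}$. Then
$\Phi\omega$ is a Poisson process of intensity $\widetilde\rho=\rho\det(1+\nabla\xi)$.
The second moment of the relative density of its law with respect to that of $\omega$
is $\exp\int(\widetilde\rho-\rho)^2/\rho$. The same formula holds with the roles
exchanged. Both exponents are $\pe b^C\ep^{4-2\beta}$ and hence bounded. So the two
laws have the same events of negligible probability.

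The potential of $\Phi\omega$ at $\Phi(x)$ differs from $W(x)$ by
\[
 \int\big[V(\Phi x-\Phi y)-V(x-y)\big](\omega-\rho)(dy)
 +\big(V*(\widetilde\rho-\rho)\big)(\Phi x)+W_{\rm out}(\Phi x)-W_{\rm out}(x).
\]
The first integrand is $O(\|\nabla\xi\|_\infty\<x-y\>^{-\beta})$, so the first term
is $\pe b^C\ep^{3-\beta}$. The difference of $W_{\rm out}$ obeys the same bound. The
middle term equals $\Pi(x)$ up to two kinds of error. The cutoff in $\xi$ costs
$O_\pe(\ep^3r_3^3/r_1)=O_\pe(\ep b^{-3})$. The difference $V-c_0|\cdot|^{-\beta}$, the
nonlinear part of the determinant and the shift by $\Phi$ cost
$O_\pe(b^C\ep^{1+c})$.

The unitary change of variables induced by $\Phi$ changes $H_0$ by
$O_\pe(b^C\ep^{3-\beta})\<p\>^2$ in the sense of forms. So after this change of
variables, the Hamiltonian of $\Phi\omega$ differs from $H_s$ by
$O_\pe(\ep b^{-3})\<p\>^2$. Since $\|\<p\>Y\|^2\prec1/\ep$, the two resolvents differ
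by $Y\,O_\pe(b^{-3})\,Y$, where $Y$ belongs to the transformed Hamiltonian. The map
$\Phi$ moves points by $o(1)$.

There are two consequences. The bounds $\|1_{B_r}G1_{B_{r'}}\|\pe\sqrt{rr'}$,
(\ref{pt}) and (\ref{flux}) hold for $G_s$, with a loss $\Lambda^C$. And it suffices to
show that $\|g\|_\HS\pe b^{-c}$, where
\[
 g:=1_B\big(G_s(z)-G_s(z_1)\big)1_{B'}=\sum_Qg_Q,\qquad
 g_Q:=(z-z_1)1_BG_s(z)1_QG_s(z_1)1_{B'} .
\]

\emph{Step 2: the terms $g_Q$.}
Cubes at distance greater than $r_3$ are negligible by (\ref{CT}). Those within
distance $r_2$ contribute $\pe\eta_1r_2\pe b^{-1/2}$ in total. For an active cube,
(\ref{pt}) and (\ref{flux}) give
\begin{equation}\label{gQ}
 \|g_Q\|_\HS\pe\eta_1r_1b^{-c}=b^{-1-c}.
\end{equation}

The average of $g_Q$ over $s_Q$ alone is negligible. Indeed, $g_Q$ is bounded and
analytic for $\operatorname{Im}s_Q\le0$, so we can shift the Gaussian integral to
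$\operatorname{Im}s_Q=-1$. There the function $G_s(z_1)1_{B'}\varphi$ solves, on $3Q$,
the homogeneous equation with spectral parameter $z_1+i\Lambda/r_1$. It is therefore
negligible on $Q$, by (\ref{CT}) and a cutoff.

Let $g^Q$ be $g$ with $s_Q$ resampled. The second order resolvent identity gives
\[
 \|g-g^Q\|_\HS\pe r_1^{-1}\sum_{z'=z,z_1}
 \|1_BG_s(z')1_{5Q}\|_\HS\,\|1_{5Q}G_s(z')1_{B'}\|_\HS .
\]
By the Schwarz inequality and (\ref{pt}),
\begin{equation}\label{infl}
 \sum_{Q\text{ active}}\|g-g^Q\|_\HS\pe r_3/r_1\pe b .
\end{equation}

\emph{Step 3: moments.}
All norms and scalar products in this step are Hilbert--Schmidt. Put
$F(g)=\|g\|^{2k-2}g$. For active $Q$, Step 2 gives
$\bE\<g_Q,F(g)\>=\bE\<g_Q,F(g)-F(g^Q)\>$ up to a negligible error. By (\ref{gQ}) and
the exchangeability of $(g,g^Q)$, this is
$\pe b^{-1-c}\,\bE\|g-g^Q\|\|g\|^{2k-2}$. Summing with (\ref{infl}), we get
\[
 \bE\|g\|^{2k}\lesssim\Lambda^Cb^{-c}\big(\bE\|g\|^{2k-1}+\bE\|g\|^{2k-2}\big)
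\]
up to a negligible error, with $C$ and $c$ independent of $k$. Hence
$\bE\|g\|^{2k}\lesssim(\Lambda^Cb^{-c})^k$ for every $k$, and
$\|g\|\pe b^{-c/2}$. \qed

\section{Wigner Transform of the Main Term}\label{S:wig}

Fix $\Lambda\ll R\ll R'\ll L\ll b_1$, and let $V'$, $e_q^+$, $\Omega$ and $\bB_y$ be
as in Section \ref{S:err}.

\subsection{The Collision Kernel}

\begin{lemma}\label{L:ker}
The function $(q'-q)f(q',q)$ belongs to $L^2(S^2\times S^2)$ and depends continuously
on the energy. For every Schwartz function $a(p)$, as $\ep\to0$,
\[
 \varrho_0\big\<e_q^+,i[V^{\le R},a(p)]e_q^+\big\>\to\cL a(q).
\]
The convergence is uniform in $q\in\operatorname{supp}\chi_0$ and for $a$ in bounded
sets.
\end{lemma}
\begin{proof}
Let $G'=(H_0+V'-E-i0)^{-1}$. Let $\Gamma$ be the restriction to the energy shell,
normalized by $\Gamma^*\Gamma=\delta(H_0-E)$. The scattering matrix of $V'$ is
$1-2\pi i\Gamma(V'-V'G'V')\Gamma^*$, and the same formula holds for $V$ \cite{Ya}.
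Since $w_0^{-2}(V'-V)\to0$ uniformly, it converges in norm to $S(E)$.

Also $\|w_x(1-G'V')\Gamma^*\|\lesssim1$, uniformly in $x$ and $R'$. By (\ref{ell}),
$\int_{S^2}|e_q^+(x)|^2dn\lesssim1$, where $q=|q|n$. Rotation invariance then gives,
for each $q$,
\[
 \|1_{B(0,\ell)}e_q^+\|\lesssim\ell^{3/2}.
\]
The outgoing solution $(p-q)e_q^+$ equals $iG'(\nabla V')e_q^+$. Therefore
\[
 \|1_{B(0,\ell)}(p-q)e_q^+\|\lesssim\ell^{1/2+\sigma/4}.
\]

Comparing far fields in the last identity, we find for the amplitude $f'$ of $V'$
\[
 (q'-q)f'(q',q)=\frac i{2\pi}\big\<e^{iq'\cdot x},(1-V'G')(\nabla V')e_q^+\big\>.
\]
The part of $\nabla V'$ in $|x|\sim\ell$ contributes
$O(\ell^{-2-\sigma}\ell^{1/2+\sigma/4}\ell^{3/2})$ in $L^2(S^2\times S^2)$. These bounds
are summable. Each part is continuous in $E$ and converges uniformly as $R'\to\infty$.
So $(q'-q)f'$ converges in $L^2$, uniformly in $E$. The limit is the kernel of a
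multiple of $[p,S]$, that is, $(q'-q)f$. This proves the first claim.

Let $a$ be real and put $g=V'e^+_q$. Then $e_q^+=e^{iq\cdot x}-G_0g$ and
$\widehat g(q')=-2\pi f'(q',q)$. Hence
\[
 \<e_q^+,i[V',a]e_q^+\>=2\operatorname{Im}\<g,(a(p)-a(q))G_0g\>
 =|q|\int_{S^2}|f'|^2\big[a(|q|n)-a(q)\big]dn .
\]
The mean of the bracket over a circle around $q$ is $O(|q'-q|^2)$. So the right side
tends to $\cL a(q)/\varrho_0$.

It remains to treat the radial potential $U=V'-V^{\le R}$. It decays rapidly at
infinity and satisfies $|\nabla U|\lesssim(R+|x|)^{-2-\sigma}$. Write
$e_q^+=e^{iq\cdot x}m$, and write $a(p)$ as a superposition of translations. Then
\[
 \<e_q^+,[U,\tau_v]e_q^+\>=e^{iq\cdot v}\int\overline{m(x)}\,m(x+v)\big[U(x)-U(x+v)\big]dx .
\]
By the bounds on $m$ and $\nabla m$ above, the integral equals
$-v\cdot\int|m|^2\nabla U+O(\<v\>^CR^{-\sigma/2})$. The vector $\int|m|^2\nabla U$ is
parallel to $q$ by symmetry. Conservation of the current gives
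\[
 q\cdot\int|m|^2\nabla U=-\int\operatorname{Im}(\overline m\nabla m)\cdot\nabla U
 =O(R^{-\sigma/2}).\qedhere
\]
\end{proof}

\subsection{The Weak Form of the Equation}

\begin{proposition}\label{P:weak}
For $a\in C_c^\infty(\R^3\times(\R^3\setminus\{0\}))$, uniformly for $T\le T_0$,
\[
 \bE\Big|\int a\,d\cH^\ep_T-\int a\,d\cH^\ep_0
 -\int_0^T\!\!\int(P\cdot\nabla_Xa+\cL a)\,d\cH^\ep_S\,dS\Big|\to0 .
\]
\end{proposition}
\begin{proof}
Choose $I$ so large that it contains the energies in the support of $a$. For the model
(\ref{Sch}), the expectation does not change if we apply the same Euclidean motion to
$\psi_0$ and $a$. We may therefore average over the motions of Section \ref{S:err},
and then pass to $H$. Let $A$ and $A'$ be the Weyl quantizations of $a$ and
$P\cdot\nabla_Xa$ at $(\ep x,p)$. Define
\[
 \cC_y=i[V_y^{\le R},A],\qquad\mathcal Q=\varrho\int\Omega_y^*\cC_y\Omega_y\,dy .
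\]
Up to negligible errors, $\cC_y$ acts in $\bB_y$ and vanishes for $|y|>\ell_*$. Moreover
$\|\<x-y\>^2\cC_y\<x-y\>^2\|\lesssim R^C$.

\emph{Step 1: the operator $\mathcal Q$.}
Write $a(X,P)=\int e^{ik\cdot X}a_k(P)dk$. In $\cC_y$ we may freeze $X=\ep y$ with an
error $O(\ep R'^C)$. By (\ref{Pl}) this changes $\mathcal Q$ by $O(\ep^2R'^C)$. The
integral over $y$ then fixes the difference of the outgoing and incoming momenta to be
$\ep k$. On $\bB_0$, the derivatives of order $n$ of $e_q^+$ in $q$ are
$O(R'^{C(n+1)})$, by Lemma \ref{L:few} and the explicit kernel of $G_0$. So Lemma
\ref{L:ker} gives, in norm,
\[
 \ep^{-1}\mathcal Q=\int e^{i\ep k\cdot x}(\cL a_k)(p)\,dk+o(1).
\]
The map $k\mapsto\cL a_k$ is integrable with values in the continuous functions.
Approximating it by smooth functions, we see that
$\<\psi,\ep^{-1}\mathcal Q\psi\>$ is the integral of $\cL a$ against the Husimi function
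of $\psi$, up to $o(1)\|\psi\|^2$.

For deterministic unit vectors $\varphi$ we have $\bE\|W\varphi\|^2\lesssim b_1^{-2}$.
So the time interval $[0,R]$ contributes $o(1)$, by comparison with the free evolution.
With $t_1=T/\ep\ge R$, it suffices to prove $\bE|Z|^2\to0$ for the bounded random
variable
\[
 Z:=\<\psi_{t_1},A\psi_{t_1}\>-\<\psi_R,A\psi_R\>
 -\int_R^{t_1}\<\psi_t,(\ep A'+\mathcal Q)\psi_t\>dt .
\]
We take $a$ real, so that $Z$ is real.

\emph{Step 2: energy cutoff.}
Let $\theta$ be smooth, equal to $1$ near $I_0$ and supported in the interior of $I$.
Put $\tpsi_t=\theta(H)\psi_t$. Duhamel's formula for $\theta(H)-\theta(H_0)$ gives
$\bE\|\tpsi_0-\psi_0\|\lesssim1/b_1$.

The Fourier transform of $\tpsi_t$ over a time interval of length $O(1/\ep)$ is
$m_E(H)\tpsi_0$, with $|m_E(\lambda)|\lesssim|\lambda-E-i\ep|^{-1}$. So Plancherel's
formula gives, for any operator $\cC$ and any such interval,
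\begin{equation}\label{Kato}
 \Big|\int\<\tpsi_t,\cC\tpsi_t\>dt\Big|\lesssim|\log\ep|\sup_{E\in I}\|Y\cC Y\|,
 \qquad\eta=\ep .
\end{equation}
This holds for every initial vector of norm at most $1$. Since $i[H_0,A]=\ep A'$, it
follows from (\ref{far}) that $Z=Z_1+o(1)$ in $L^1(\mathbf P)$, where
\[
 Z_1:=\int_R^{t_1}\Big\<\tpsi_t,\Big(\sum_j\cC_{y_j}-\mathcal Q\Big)\tpsi_t\Big\>dt .
\]
We have to show that $\bE ZZ_1\to0$. By (\ref{Mecke}), up to a negligible error,
\begin{equation}\label{ZZ}
 \bE ZZ_1=\bE\int_{|y|\le\ell_*}\!\!\varrho\,dy\int_R^{t_1}
 \Big[Z^y\<\tpsi^y_t,\cC_y\tpsi^y_t\>-Z\<\Omega_y\tpsi_t,\cC_y\Omega_y\tpsi_t\>\Big]dt .
\end{equation}

The function $-i\theta(E)G(E+i\ep)\psi_0$ is the Fourier transform of a function of $t$
that equals $e^{-\ep t}(\tpsi_t+O(\ep))$ for $R\le t\le t_1$. Proposition \ref{P:err}
therefore gives
\[
 \bE\int_{|y|\le\ell_*}\!\!\varrho\,dy\int_R^{t_1}
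 \big\|1_{\bB_y}\<x-y\>^{-2}(\tpsi^y_t-\Omega_y\tpsi_t)\big\|^2dt\pe R'^{-\sigma/2}.
\]
The errors $O(\ep)$ are summed here by (\ref{Mecke}) and (\ref{Pl}). The same integral
with $\tpsi^y_t$ alone is $\pe1$, by (\ref{Mecke}), (\ref{AH}) and (\ref{Kato}). So we
may replace $\tpsi^y_t$ by $\Omega_y\tpsi_t$ in (\ref{ZZ}), with an error
$\pe R^CR'^{-\sigma/4}$. It remains to bound $R^C$ times
\begin{equation}\label{last}
 \bE\int_{|y|\le\ell_*}\!\!\ep\,|Z^y-Z|\,\kappa_0(y)\,dy,\qquad
 \kappa_0(y):=\int_R^{t_1}\|1_{\bB_y}\Omega_y\tpsi_t\|^2dt .
\end{equation}

\emph{Step 3: one obstacle hardly changes $Z$.}
By (\ref{Pl}), $\ep\int\kappa_0\lesssim R'^C$. Put
\[
 m(y):=\int\zeta\Big(\frac{\ep t}{2T_0}\Big)^2\|1_{B(y,L)}\tpsi_t\|^2dt .
\]
The bounds on the $q$-derivatives of $e_q^+$ show that the kernel of $1_{\bB_0}\Omega$
decays rapidly beyond distance $R'^C$. Hence $\kappa_0\lesssim R'^Cm$ up to a negligible
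error.

Let $U(t)=e^{-itH}$. Let $\theta_1$ be a cutoff like $\theta$ that equals $1$ on
$\operatorname{supp}\theta$, and put $\Xi=\theta_1(H)-\theta_1(H^y)$. Then
\[
 (U^y(t)-U(t))\tpsi_0=-i\int_0^tU^y(t-s)\theta_1(H^y)V_y\tpsi_s\,ds
 +U^y(t)\Xi\tpsi_0-\Xi\tpsi_t .
\]
We bound the integral by the dual form of (\ref{Kato}) for $H^y$, and the other two
terms by Duhamel's formula for $\Xi$. All three are
\[
 \pe\Big(\int_{|s|\le2T_0/\ep}\|\<x-y\>^{-\sigma/2}w_y\tpsi_s\|^2ds\Big)^{1/2}
 \pe L^{-\sigma/2}+m(y)^{1/2}
\]
up to a negligible error. Consequently
$|Z^y-Z|\pe\|\tpsi_0-\psi_0\|+L^{-\sigma/2}+m(y)^{1/2}$, and (\ref{last}) is
\[
 \pe R'^C\Big(L^{-\sigma/2}+\bE\,\ep\!\int m^{3/2}\Big).
\]

Since $\ep\int m\lesssim L^3$, the proof is finished once we show that
$\ep\int m^2\pe L^C/b_1$. Put $m_1=m*1_{B(0,L)}$. By (\ref{AH}) and (\ref{Kato}),
$m_1\pe L^C$ and $\int_{B_r}m_1\pe L^Cr$. The Schur test then gives
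$\|m_1^{1/2}G_0(E+i/b_1)m_1^{1/2}\|\pe L^C$. Taking imaginary parts, we obtain for all $v$
\[
 \|m_1^{1/2}v\|^2\pe L^C\big(b_1^{-1}\|v\|^2+b_1\|(H_0-E)v\|^2\big).
\]
Apply this to the Fourier transform $v(E)$ of $\zeta(\ep t/2T_0)\tpsi_t$, which is
negligible outside $I$. We have
\[
 \ep\int\|v\|^2dE\lesssim1,\qquad\ep\int\|(H-E)v\|^2dE\lesssim\ep^2,\qquad
 \ep\int\|Wv\|^2dE\pe b_1^{-2},
\]
the last by (\ref{WY}) and (\ref{Kato}). Since
$\int m^2=(2\pi)^{-1}\int\|m_1^{1/2}v\|^2dE$, the bound follows.
\end{proof}

\subsection{Proof of the Main Theorem}\label{S:end}

The quantity in Proposition \ref{P:weak} is a bounded quadratic form in $\psi_0$,
uniformly in $\ep$. So the proposition extends from the data (\ref{data}) to those of
the Main Theorem.

Let $\cL_n$ be $\cL$ with scattering angles below $1/n$ removed. By Lemma \ref{L:ker}, it
is a bounded jump generator on compact ranges of speeds, and it depends continuously on
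the speed. For $a$ as in Proposition \ref{P:weak}, let
\[
 a^n_S=e^{S(P\cdot\nabla_X+\cL_n)}a .
\]
This semigroup is a contraction in the supremum norm, preserves $|P|$, and commutes with
Euclidean motions. Hence, for $S\le T$, the functions $a^n_S$ have a common compact
support. Their derivatives in $X$ and $P/|P|$ are bounded uniformly in $n$ and are
continuous in $|P|$. Lemma \ref{L:ker} then gives
\[
 \delta_n:=\sup_{S\le T}\|(\cL-\cL_n)a^n_S\|_\infty\to0 .
\]

The solutions of the cutoff equations are tight, so a subsequence converges to a weak
solution of (\ref{Bol}). After mollification in $|P|$, the function $a^n_{T-S}$ is an
admissible test function. So every weak solution satisfies
\[
 \Big|\int a\,dF_T-\int a^n_T\,dF_0\Big|\le T\delta_n ,
\]
and the solution is unique.

We use the same test function in Proposition \ref{P:weak}, on a fine partition of $[0,T]$
that does not depend on $\ep$. This gives
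\[
 \limsup_{\ep\to0}\bE\Big|\int a\,d\cH^\ep_T-\int a_T^n\,d\cH^\ep_0\Big|\le T\delta_n .
\]
Since $\cH^\ep_0\to F_0$, letting $n\to\infty$ proves the theorem for $J=a$. Finally,
$\cH^\ep_T$ and $F_T$ are probability measures and $F_T(\{P=0\})=0$. The convergence
therefore extends to all bounded continuous $J$. \qed

\end{document}
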